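# Compactness of Hecke operators for curves over local fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Hecke operators of the analytic Langlands correspondence are compact and normal, for every split simple group, every hyperbolic pointed curve, and every local field of characteristic zero. For $PGL_n$ we also prove that their common kernel, taken over all closed points, is zero. In particular, the Compactness Conjecture of Etingof, Frenkel and Kazhdan holds in full for $PGL_n$ over $\mathbb C$. We also prove that Schwartz half-densities on the stack of bundles are square integrable, as conjectured by Braverman and Kazhdan.

## 1. Introduction

Let $F$ be a local field of characteristic zero, with normalized absolute value $|\cdot|$ and algebraic closure $k$. Let $G$ be a split connected simple group, $X$ a smooth projective geometrically connected curve of genus $g$ over $F$, and $S\subset X$ a reduced divisor, possibly empty. Assume
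$$c:=2g-2+\deg S>0 .$$

Let $\mathcal B$ be the stack of $G$-bundles on $X$ with Borel reductions along $S$. Its regularly stable locus is dense [EFK1, §1.1]. Let $M$ be a smooth dense open subvariety of the coarse space of that locus, and let $\mathcal H$ be the Hilbert space of square integrable half-densities on $M(F)$.

A dominant coweight $\lambda$ and a closed point $x\notin S$ define an integral operator $H_\lambda(x)$, recalled in §2.2. Put $\lambda^*=-w_0\lambda$. The **Compactness Conjecture** [EFK1, Conjecture 1.2] asserts, for $\lambda\ne0$ and rational points $x$, that:

1. the $H_\lambda(x)$ extend to commuting compact normal operators on $\mathcal H$;
2. $H_\lambda(x)^\dagger=H_{\lambda^*}(x)$;
3. their common kernel is zero.

It is the standing hypothesis of the spectral theory in [EFK1].

### Previous results

Etingof, Frenkel and Kazhdan proved the conjecture for $PGL_2$ on $\mathbb P^1$ with parabolic points [EFK2]. Klyuev proved it for $PGL_2$ in genus one over $\mathbb C$ [Kl]. To my knowledge, even boundedness was open in every genus $g\ge2$.

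Braverman and Kazhdan conjectured that Schwartz half-densities on the stack are square integrable; this is part of [BK2, Conjecture 3.5(3)]. For rank two bundles, convergence of the relevant integrals on the very stable locus is proved in [BKP2]. Square integrability is proved in [KP] for $PGL_2$ on $\mathbb P^1$ with parabolic points, over non-archimedean fields.

### New results

**Theorem A.** Let $\lambda\neq0$, and let $x\notin S$ be a closed point. For every $\psi\in\mathcal H$, the integral $H_\lambda(x)\psi$ converges absolutely almost everywhere. The operators $H_\lambda(x)$ are compact, normal and pairwise commuting, and $H_\lambda(x)^\dagger=H_{\lambda^*}(x)$.

**Theorem B.** For $G=PGL_n$, the operators $H_{\omega_1}(x)$, with $x$ ranging over the closed points of $X\setminus S$, have zero common kernel. Hence $\mathcal H$ is the Hilbert sum of finite-dimensional joint Hecke eigenspaces.

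**Theorem C.** Every Schwartz half-density on $\mathcal B$ defines an element of $\mathcal H$. More precisely, $\pi_*f\in\mathcal H$ for every test section $f$ in the sense of §2.1.

Thus (1) and (2) hold for all $G,X,S,F$ as above, and the whole conjecture holds for $PGL_n$ over $\mathbb C$. When $F\ne\mathbb C$, rational points alone do not suffice in (3); see the remark ending §6. I do not prove (3) for other groups, and I do not treat positive characteristic.

### Method

We start from the mechanism of Braverman, Kazhdan and Polishchuk [BKP1, §5.1], which builds on [BK1]. Because Schubert varieties have rational singularities, Hecke operators preserve Schwartz half-densities on the whole stack, unstable bundles included.

In §3 we use the same singularities with the local coordinate on $X$ replaced by a degeneration parameter. This proves Theorem C. In §4 we construct one positive Schwartz half-density $\varphi$ that dominates all the others up to constants. Then $H_\lambda(x)\varphi\le C\varphi$, and Schur's test gives boundedness. A refinement of the domination gives compactness.

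## 2. Preliminaries

Until §5.3 we assume that $G$ is adjoint, so that $M$ is an open substack of $\mathcal B$. Inequalities between half-densities are meant almost everywhere.

### 2.1. Test sections

The stack $\mathcal B$ is smooth with affine diagonal. Its open substacks of finite type have the form $[U/GL_N]$ with $U$ a smooth separated variety (see [BKP1, §5.3]). By Hilbert 90, all their $F$-points lift to $U(F)$.

For $y\in\mathcal B$, let $\mathfrak a_y$ be the sheaf of sections of the adjoint bundle that lie in the given Borel subalgebras along $S$. The tangent complex at $y$ is $R\Gamma(\mathfrak a_y)[1]$, and the canonical bundle of $\mathcal B$ is $K=\det R\Gamma(\mathfrak a)$.

A *chart* is a smooth morphism $\pi:U\to\mathcal B$ from a variety, not necessarily connected. A *test section* is a continuous, nonnegative, compactly supported section $f$ of $|\omega_U|\otimes|\pi^*K|^{-1/2}$ on $U(F)$. Integration along the fibres gives a half-density $\pi_*f$ on $M(F)$, a priori possibly infinite. For measurable $\psi\geq 0$,
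$$\langle\pi_*f,\psi\rangle=\int_{U(F)}f\,\pi^*\psi .$$

**Lemma 2.1 (transfer).** Let $\pi:U\to\mathcal B$ and $\pi':V\to\mathcal B$ be charts. Suppose $u\in U(F)$ and $v\in V(F)$ have isomorphic images, and let $\Omega$ be a neighbourhood of $v$. There is a positive linear map $\tau$, from test sections supported in a sufficiently small neighbourhood of $u$ to test sections supported in $\Omega$, such that $\pi'_*\tau f=\pi_*f$.

*Proof.* Both projections from $(U\times_{\mathcal B}V)(F)$ are submersions. Choose a continuous compactly supported density $\beta\ge0$ along the fibres of $\mathrm{pr}_U$, supported over $\Omega$, whose fibre integrals equal $1$ near $u$. Put $\tau f=\mathrm{pr}_{V*}(\beta\,\mathrm{pr}_U^*f)$ and apply Fubini. ∎

The same proof works for $\mathcal B\times\mathcal B$ and for $\mathcal B\times\mathbb A^N$. If $\beta$ is chosen smooth, then $\tau$ preserves smoothness. For non-archimedean $F$, smooth means locally constant.

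### 2.2. Hecke operators

Let $Z=Z_\lambda(x)$ classify pairs $y_1,y_2\in\mathcal B$ identified away from $x$, with $y_1$ in position $\lambda$ relative to $y_2$ at every geometric point over $x$. Both projections $p_i:Z\to\mathcal B$ are smooth. Their relative tangent spaces are $\mathfrak a_i/(\mathfrak a_1\cap\mathfrak a_2)$, where $\mathfrak a_i=\mathfrak a_{y_i}$.

Fix a local coordinate $t$ at $x$. The Killing form and the residue $\operatorname{Res}_x(a,b)\,dt$ put these two tangent spaces in duality. This gives
$$\omega_Z^2\simeq p_1^*K\otimes p_2^*K,\tag{2.1}$$
the square of the Beilinson–Drinfeld isomorphism used in [EFK1, Theorem 1.1]. The Hecke operator is defined by
$$\langle H_\lambda(x)\psi,\psi'\rangle=\int p_1^*\psi\;\overline{p_2^*\psi'},$$
where the integral is over the $F$-points of the part of $Z$ above $M\times M$. Changing $t$ multiplies it by a positive constant. We have
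$$H_\lambda(x)^\dagger=H_{\lambda^*}(x),\qquad H_\lambda(x)H_\mu(x)=H_{\lambda+\mu}(x),\qquad H_\lambda(x)H_\mu(x')=H_\mu(x')H_\lambda(x).\tag{2.2}$$

The first identity is the symmetry of (2.1). The second is [EFK1, Proposition 1.4], due to [BK1]: the correspondence $Z_{\lambda+\mu}$ is dense and open in the composite one, compatibly with the residue pairings. The third, for $x\ne x'$, holds because the pairings at distinct points are independent (compare [BKP1, Theorem 5.3]).

These are identities of correspondences equipped with densities. By Tonelli's theorem they hold on all nonnegative measurable half-densities, with no boundedness assumption.

### 2.3. Schubert varieties

Let $\mathrm{Gr}_\mu$ be the $G[[t]]$-orbit of $t^\mu$ in the affine Grassmannian. Its dimension is $r(\mu)=\sum_{\alpha>0}\langle\alpha,\mu\rangle$. A point of the Grassmannian defines a lattice $\Lambda\subset\mathfrak g((t))$. With $\Lambda_0=\mathfrak g[[t]]$ and $N\gg0$, let $\mathcal D$ be the line bundle with fibre
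$$\det(\Lambda/t^N\Lambda_0)\otimes\det(\Lambda_0/t^N\Lambda_0)^{-1}.$$

The variety $\overline{\mathrm{Gr}}_\mu$ is Gorenstein with rational singularities, and the residue pairing identifies the restriction of $\mathcal D$ with $\omega^2_{\overline{\mathrm{Gr}}_\mu}$ ([Fa], [BK1, §2]).

Fix a projective resolution $\rho:Y\to\overline{\mathrm{Gr}}_\mu$ that is an isomorphism over $\mathrm{Gr}_\mu$ and is equivariant for $G[[t]]$ and loop rotation. By functorial resolution, we may assume that the boundary has simple normal crossings and that the preimage of each smaller Schubert variety is a divisor. Then, equivariantly,
$$\omega_Y^2\simeq\rho^*\mathcal D\,(2\Delta),\qquad\Delta=\sum a_EE,\quad a_E\ge0.\tag{2.3}$$

**Lemma 2.2.** If a boundary component $E$ has image $\overline{\mathrm{Gr}}_\nu$, then $2(a_E+1)\ge r(\mu)-r(\nu)$.

*Proof.* Write $r(\mu)-r(\nu)=2m$. By [KWWY, §2], the transversal slice to $\mathrm{Gr}_\nu$ in $\overline{\mathrm{Gr}}_\mu$ has dimension $2m$ and symplectic singularities. Its symplectic form $\varpi$ has nonzero weight under loop rotation.

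By transversality and equivariance, $Y$ restricts to a resolution of the slice. In it, $E$ cuts out a smooth projective divisor $E'$ of discrepancy $a_E$. The form $\varpi$ extends regularly to this resolution. By Cartan's formula for loop rotation it is the differential of a regular $1$-form. Regular $1$-forms on $E'$ are closed, so $\varpi$ restricts to zero on $E'$.

If $z$ is a local equation of $E'$, we therefore have $\varpi=z\beta_2+dz\wedge\beta_1$ with $\beta_1,\beta_2$ regular. Hence $\varpi^m$ is divisible by $z^{m-1}$. Since $\varpi^m$ generates the canonical sheaf of the slice, $a_E\ge m-1$. ∎

The next lemma is the construction of [BKP1, §5.1], with positivity recorded. Let $\widetilde Z$ be obtained from the closed Hecke correspondence by resolving the fibres of $p_2$ as above. Then $p_2:\widetilde Z\to\mathcal B$ is smooth and $p_1$ is projective.

**Lemma 2.3.** Let $f$ be a test section on a chart $\pi:U\to\mathcal B$, and put $U'=U\times_{\mathcal B,p_1}\widetilde Z$. There is a test section $f'$ on the chart $p_2:U'\to\mathcal B$ such that
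$$H_\lambda(x)(h\cdot\pi_*f)=p_{2*}(p_1^*h\cdot f')$$
for every measurable function $h\ge0$ on $M(F)$.

*Proof.* On $\widetilde Z$ we have $p_1^*K=p_2^*K\otimes\mathcal D$. So (2.3) extends (2.1) to a regular map $p_1^*K\to p_2^*K\otimes\omega_{p_2}^2$. Pull $f$ back to $U'$ and apply the square root of the absolute value of this map. The result $f'$ is continuous, and it has compact support because $U'\to U$ is proper. The formula is Tonelli's theorem. ∎

## 3. Square integrability

We now prove Theorem C. Let $U_1,U_2$ be affine charts of $\mathrm{Bun}_G$, the stack without parabolic structure. Shrinking them, choose generators $\eta_i$ of $\omega_{U_i}^2\otimes K_{\mathrm{Bun}_G}^{-1}$.

The variety $W=U_1\times_{\mathrm{Bun}_G}U_2$ is smooth and affine. It carries two bundles $P_1,P_2$ and an isomorphism $\gamma:P_2\to P_1$. The product $\eta=\eta_1\eta_2$ generates $\omega_W^2$.

Write $W$ as the complement of a simple normal crossing divisor in a smooth variety $\overline W$ proper over $U_1\times U_2$. Let $D$ be a geometric boundary component, and let $v_D$ be the order along $D$ of $\eta$ as a section of $\omega_{\overline W}(\log D)^2$.

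Both bundles extend across $D$, but $\gamma$ may have a pole. Let $\mu$ be the relative position of the two extensions at the generic point of $X\times D$. For $s\in S(k)$, let $\mu_s\le\mu$ be their relative position after restriction to $s$. Put $r=r(\mu)$ and $r_s=r(\mu_s)$.

**Proposition 3.1.** We have $r>0$ and
$$v_D\ \ge\ r(2g-2)+\sum_{s\in S(k)}(r-r_s).$$

*Proof.* We work over $k$.

**Step 1: a generic arc.** Choose étale coordinates $z_1,\dots,z_d$ at the generic point of $D$, with $D=\{z_1=0\}$. Adjoin independent variables to form $\kappa=k(D)(c_{j,n}:1\le j\le d,\ n\ge1)$. Put $R=\kappa[[\epsilon]]$ and $L=\kappa((\epsilon))$. Consider the arc $\operatorname{Spec}R\to\overline W$, centred at the generic point of $D$, given by
$$z_j\mapsto z_j|_D+\sum_{n\ge1}c_{j,n}\epsilon^n .$$

The order in $\epsilon$ computes the order along $D$. Let $\Theta$ be the pullback of $T_{\overline W}(-\log D)$. It is an $R$-lattice in $\Theta_L=T_W\otimes L$.

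A $k$-derivation $\partial$ of $\kappa$ acts on $R$ coefficientwise and so defines an element of $\Theta$. *Every element of $\Theta$ arises in this way*, because $\partial$ can be prescribed arbitrarily on the $c_{j,n}$ and on the $z_j|_D$ with $j\ge2$.

Pull $P_1,P_2$ back to $X_R$ and $\gamma$ back to $X_L$. If $\mu=0$, then $\gamma$ extends in codimension one. It then extends over $X_R$, since the scheme of isomorphisms is affine over $X_R$. The arc would thus lie in $W$, which it does not. Hence $r>0$.

The bundle $P_1$ defines a $G[[\epsilon]]$-torsor on $X_\kappa$. The pair $(P_2,\gamma)$ gives a section of the associated $\overline{\mathrm{Gr}}_\mu$-bundle, lying generically in $\mathrm{Gr}_\mu$. Since $X_\kappa$ is a smooth curve, this section lifts to a section $\sigma$ of the associated $Y$-bundle.

**Step 2: a comparison lattice.** Let $\mathfrak g_i$ be the adjoint bundle of $P_i$ on $X_R$. Using $\gamma$, regard both as subsheaves of $\mathfrak g_L=\mathfrak g_1[1/\epsilon]$. Put
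$$\mathfrak g_+=\mathfrak g_1+\mathfrak g_2,\qquad Q_1=\mathfrak g_+/\mathfrak g_2,\qquad Q_2=\mathfrak g_+/\mathfrak g_1 .$$
The sheaves $\mathfrak g_L/\mathfrak g_i$ are torsion free over $\mathcal O_{X_\kappa}$. So $Q_1$ and $Q_2$ are vector bundles of rank $r$ on $X_\kappa$.

Let $T_i=T_{U_i}\otimes R$. An element of $\Theta_L$ consists of vectors $\xi_i\in T_i\otimes L$ together with an isomorphism between their Kodaira–Spencer torsors under $\mathfrak g_L$. If $\xi_i\in T_i$, its torsor comes from a $\mathfrak g_i$-torsor on $X_R$.

Let $\Theta_0\subset\Theta_L$ consist of the elements for which both $\xi_i$ lie in $T_i$ and the isomorphism comes from an isomorphism of the induced $\mathfrak g_+$-torsors. There is an exact sequence
$$0\to H^0(\mathfrak g_+)\to\Theta_0\to T_1\oplus T_2\to H^1(\mathfrak g_+)\to0.$$
The last map is onto because $T_i\to H^1(\mathfrak g_i)$ is onto, by smoothness of the charts, and $H^2$ vanishes on $X_R$. Therefore $\Theta_0$ is a lattice, and
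$$\det\Theta_0=\det T_1\otimes\det T_2\otimes\det R\Gamma(\mathfrak g_+).$$

By construction, $\eta$ generates the dual of
$$(\det T_1\otimes\det T_2)^2\otimes\det R\Gamma(\mathfrak g_1)\otimes\det R\Gamma(\mathfrak g_2).$$
Also
$$\det R\Gamma(\mathfrak g_+)=\epsilon^{-\chi(Q_2)}\det R\Gamma(\mathfrak g_1)=\epsilon^{-\chi(Q_1)}\det R\Gamma(\mathfrak g_2).$$
So $\eta$ has valuation $-\chi(Q_1)-\chi(Q_2)$ on a generator of $(\det\Theta_0)^2$. Let $\ell$ be the length of $\Theta/(\Theta\cap\Theta_0)$. Since $\epsilon^\ell\det\Theta\subset\det\Theta_0$,
$$v_D\ge-\chi(Q_1)-\chi(Q_2)-2\ell.\tag{3.1}$$

**Step 3: bounding $\ell$.** Elements of $\Theta$ have $\xi_i\in T_i$, because $\overline W$ maps to $U_i$. The obstruction to lying in $\Theta_0$ is therefore an $R$-linear map
$$o:\Theta\to H^0(\mathfrak g_L/\mathfrak g_+),\qquad\ker o=\Theta\cap\Theta_0.$$

To compute $o$, trivialize both bundles over $\mathcal O(X')[[\epsilon]]$, with $X'$ affine and étale over $X_\kappa$. A derivation $\partial$ of $\kappa$ acts on $X_\kappa=X\times_k\kappa$ and lifts to $X'$. The trivializations trivialize the first-order deformations of $P_1,P_2$ in the direction $\partial$, and $\gamma$ is deformed by $\partial\gamma$. Thus, up to sign,
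$$o(\partial)=(\partial\gamma)\gamma^{-1}\bmod\mathfrak g_+ .$$

Let $\mathcal T$ be the pullback by $\sigma$ of the vertical tangent bundle of the $Y$-bundle. The corresponding tangent sheaf for the Grassmannian is $\mathfrak g_L/\mathfrak g_2$. The differential of $\rho$ maps $\mathcal T$ to this sheaf, and is generically an isomorphism onto $Q_1$. It is therefore injective. Its image contains $Q_1$, because $G[[\epsilon]]$ acts on $Y$. Thus
$$Q_1\subset\mathcal T\subset\mathfrak g_L/\mathfrak g_2 .$$

For each $s\in S(k)$ with $\mu_s\ne\mu$, choose a component $E_s$ of $\rho^{-1}(\overline{\mathrm{Gr}}_{\mu_s})$ containing $\sigma(s)$. It is $G[[\epsilon]]$-invariant, and its image is $\overline{\mathrm{Gr}}_{\mu_s}$. Let $\mathcal T'\subset\mathcal T$ consist of the sections tangent to $E_s$ at each such $s$. By invariance, $Q_1\subset\mathcal T'$.

In our trivializations $\sigma$ is a $k$-morphism $X'\to Y$. Its derivative $\partial\sigma$ is a local section of $\mathcal T$ that maps to $(\partial\gamma)\gamma^{-1}\bmod\mathfrak g_2$. Since $s$ is defined over $k$, the derivation $\partial$ preserves the ideal of $s$. Applying this to the pullback of an equation of $E_s$ shows that $\partial\sigma\in\mathcal T'$.

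By Step 1, all of $o(\Theta)$ therefore lies in $H^0(\mathcal T'/Q_1)$. Hence
$$\ell\le\deg\mathcal T'-\deg Q_1.\tag{3.2}$$

**Step 4: degrees.** The pullback of $\mathcal D$ along $\sigma$ is $\det Q_2\otimes(\det Q_1)^{-1}$. So (2.3) gives
$$-2\deg\mathcal T=\deg Q_2-\deg Q_1+2\deg\sigma^*\Delta .$$
Combining this with (3.1), (3.2) and Riemann–Roch,
$$\begin{aligned}
v_D&\ge r(2g-2)+\deg Q_1-\deg Q_2-2\deg\mathcal T'\\
&=r(2g-2)+2\deg\sigma^*\Delta+2\,\#\{s:\mu_s\ne\mu\}\\
&\ge r(2g-2)+\sum_{\mu_s\ne\mu}2(a_{E_s}+1).
\end{aligned}$$
Lemma 2.2 finishes the proof. ∎

**Proof of Theorem C.** By Lemma 2.1 and a partition of unity, it suffices to bound $\langle\pi_{1*}f_1,\pi_{2*}f_2\rangle$ for test sections $f_i$ on charts of the form $U_i\times_{\mathrm{Bun}_G}\mathcal B$. This pairing is an integral over the $F$-points of the flag bundle $W\times_{\mathrm{Bun}_G}\mathcal B$. We first integrate over the flags.

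For a closed point $s\in S$, the isomorphism class of the torsor $P_i|_s$ is locally constant on $U_i(F)$. If this torsor has a Borel reduction, it is trivial. In local trivializations, the integral over the flags at $s$ is at most a constant times
$$\Xi(\gamma_s)=\int_{(G/B)(F(s))}(m\cdot\gamma_{s*}m)^{1/2},$$
where $m$ is a density invariant under a good maximal compact subgroup. This is Harish-Chandra's function.

Let $N$ be the number of positive roots. Harish-Chandra's estimate ([HC1], [Wa, §II.1]) gives, for every $\delta>0$,
$$\Xi(\gamma_s)\le C_\delta\,\|\wedge^N\!\operatorname{Ad}\gamma_s\|_{F(s)}^{-(1-\delta)/2}.$$
The bundle map $\Gamma=\bigotimes_{s\in S(k)}\wedge^N\operatorname{Ad}\gamma_s$ is defined over $F$. It remains to show that $\|\Gamma\|^{-(1-\delta)/2}|\eta|^{1/2}$ is integrable on compact subsets of $\overline W(F)$.

After blowing up in the boundary, we may assume that the matrix entries of $\Gamma$ generate an invertible fractional ideal. Its pole order along $D$ is $\sum_sr_s$. In local coordinates that include the boundary equations $z_D$, our measure is thus bounded by a constant times
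$$\prod_D|z_D|^{b_D-1}\,|dz|,\qquad 2b_D=v_D+(1-\delta)\sum_sr_s .$$
By Proposition 3.1, $2b_D\ge r(c-\delta\deg S)$. This is positive for small $\delta$, so the integral converges. ∎

## 4. A dominating half-density

We use the following standard facts in characteristic zero ([Sc], [RR]). A $G$-bundle over $F$ has a canonical Harder–Narasimhan parabolic reduction over $F$, with semistable Levi bundle and dominant rational slope $\mu$. An irreducible representation of the Levi that has a weight $\alpha$ gives a semistable vector bundle of slope $\langle\alpha,\mu\rangle$. A family of bundles is bounded exactly when it has finitely many Harder–Narasimhan types.

Choose an open substack of finite type of $\mathrm{Bun}_G$ containing all bundles with $\langle\alpha,\mu\rangle\le c$ for every simple root $\alpha$. Let $\mathcal U\subset\mathcal B$ be its preimage.

### 4.1. Points of $\mathcal U$

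**Lemma 4.1.** There are a chart $\pi_0:U_0\to\mathcal B$ and a test section $f_0$ such that every object of $\mathcal U(F)$ is isomorphic to $\pi_0(u)$ for some $u$ with $f_0(u)>0$.

*Proof.* Since $\mathcal B\to\mathrm{Bun}_G$ is projective, we may ignore $S$. Say that a test section *covers* the objects isomorphic to images of points where it is positive. In any family of bundles over a variety $T$, being covered by a given test section is an open condition on $T(F)$, because smooth maps are open on $F$-points. Hence a compact subset of $T(F)$ is covered by one test section, on a finite disjoint union of charts.

A bundle degenerates to the bundle induced from its Harder–Narasimhan Levi bundle, in a family over $\mathbb A^1$ that is constant away from $0$. So it suffices to cover these induced bundles. They come from finitely many components of stacks of semistable Levi bundles.

Such a component has the form $[V/GL_N]$ and has a projective good moduli space ([Ra], [GS]; see also [AHH, §8]). In particular, there is an invariant affine morphism from $V$ to a projective variety $\overline M$. It suffices to find a compact subset of $V(F)$ that meets every $GL_N(F)$-orbit.

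Cover $\overline M(F)$ by finitely many compact subsets of affine open sets. Embed the preimage of each of these affine open sets as a closed invariant subvariety of a representation $E$. Over the corresponding compact set, the generating invariants of $E$ are bounded. Consider
$$C=\{v\in E(F):\ \|hv\|\ge\tfrac12\|v\|\text{ for all }h\in GL_N(F)\}.$$

This set is closed and stable under scalars. By Kempf's theorem [Ke], every $F$-point of the null cone is sent to $0$ by a cocharacter defined over $F$. So $C$ meets the null cone only in $0$. By homogeneity, a subset of $C$ on which the invariants are bounded is itself bounded. Every orbit meets either $C$ or the unit ball, and the claim follows. ∎

### 4.2. Points outside $\mathcal U$

Here we use contraction along very unstable strata. The idea comes from Drinfeld and Gaitsgory [DG]; see also [BK2, Claim 3.3]. We need a version that gives inequalities.

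**Lemma 4.2.** Let $y\in\mathcal B(F)$ lie outside $\mathcal U$. There is a cocharacter $\mathbb G_m\to\operatorname{Aut}(y)$ whose grading $\mathfrak a_y=\bigoplus\mathfrak a^j$ satisfies $H^1(\mathfrak a^j)=0$ for $j<0$. Moreover, the numbers $w^i=\sum_jj\,h^i(\mathfrak a^j)$ satisfy
$$w^1>0,\qquad w^0+w^1>0.$$

*Proof.* Some simple root has $\langle\alpha,\mu\rangle>c$. Enlarge the Harder–Narasimhan reduction to the maximal parabolic whose radical contains $\alpha$. The twisted unipotent radical has a central filtration whose quotients are vector bundles $\mathfrak n_j$. These are extensions of semistable bundles of slope greater than $c$. Hence $H^1(\mathfrak n_j(-S))=0$.

Levi reductions form a torsor under this unipotent group scheme. By the vanishing, every Levi reduction over $S$ extends to $X$. At each point of $S$, the parabolic and the given Borel subgroup contain a common maximal torus. Choose the Levi containing that torus, and extend it to $X$.

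The centre of the Levi now acts on $y$. Choose a central cocharacter with negative weights on the radical. Each $\mathfrak a^j$ with $j<0$ contains some $\mathfrak n_i(-S)$ with torsion quotient, or is zero. So $H^1(\mathfrak a^j)=0$ for $j<0$.

The weight $j$ and weight $-j$ parts of the adjoint bundle are dual. A Borel subalgebra contains exactly one of each pair of opposite root spaces. Riemann–Roch therefore gives, for $j>0$,
$$\chi(\mathfrak a^j)+\chi(\mathfrak a^{-j})=-c\operatorname{rk}\mathfrak a^j .$$
Thus $h^1(\mathfrak a^j)\ge h^0(\mathfrak a^{-j})+c\operatorname{rk}\mathfrak a^j$. Multiplying by $j$ and summing over $j>0$ gives both inequalities. ∎

**Lemma 4.3.** For such a $y$, there are a chart $\pi:V\to\mathcal B$, a point $v\in V(F)$ above $y$, and a compact coordinate polydisc $B=B_0\times B_+$ centred at $v$, with $\dim B_+>0$, having the following properties.

1. Points of $B\setminus(B_0\times\{0\})$ map to objects whose automorphism groups have dimension less than $\dim\operatorname{Aut}(y)$.
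2. There are a positive continuous section $m$ of $|\omega_V|\otimes|\pi^*K|^{-1/2}$ near $B$, a number $0<q<1$, and a diagonal linear map $t$ that fixes $B_0$ and strictly contracts $B_+$, such that
$$\pi_*(1_{tA}\,m)=q\,\pi_*(1_A\,m)\quad\text{for all Borel sets }A\subset B.$$

*Proof.* Present a neighbourhood of $y$ as $[U/GL_N]$ and lift $y$ to $v\in U(F)$. The cocharacter of Lemma 4.2 fixes $v$. By Sumihiro's theorem, $v$ has a $\mathbb G_m$-invariant affine neighbourhood.

Choose an invariant complement to $\mathfrak{gl}_N\cdot v$ in $T_vU$, and local coordinates that are eigenfunctions adapted to this decomposition. Setting the orbit coordinates to zero and shrinking gives an invariant smooth subvariety $V$, transversal to the $GL_N$-orbits, with $T_vV\simeq H^1(\mathfrak a_y)$. So $V$ is a chart, and $\pi$ is $\mathbb G_m$-invariant.

The remaining coordinates satisfy $z_i(tu)=t^{w_i}z_i(u)$, with $w_i\ge0$ and $\sum w_i=w^1>0$. Fix $t\in F$ with $0<|t|<1$. A small enough polydisc $B$ is mapped into itself by $t$. Split it as $B_0\times B_+$ according to whether $w_i=0$ or $w_i>0$.

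At a point outside $B_0\times\{0\}$, the Euler vector field is nonzero. It is tangent both to $V$ and to the $GL_N$-orbit. By transversality that orbit has dimension at least $\operatorname{codim}V+1$, whereas the orbit of $v$ has dimension $\operatorname{codim}V$. This proves (1).

Choose an eigensection $e$ generating $\pi^*K$ near $v$. It has weight $w^0-w^1$, while $dz$ has weight $-w^1$. For $m=|dz|\,|e|^{-1/2}$ we get
$$t_*m=|t|^{-(w^0+w^1)/2}m.$$
Since $\pi$ is invariant, (2) holds with $q=|t|^{(w^0+w^1)/2}<1$. ∎

### 4.3. Domination

Put $\varphi=\pi_{0*}f_0$. By Theorem C, $\varphi\in\mathcal H$.

Call a decreasing sequence $(f_n)$ of test sections on a chart $U$ *negligible* if, for every $y\in\mathcal U(F)$, it tends to zero almost everywhere on the manifold $(U\times_{\mathcal B}y)(F)$.

**Proposition 4.4.** Let $\pi:U\to\mathcal B$ be a chart.

(a) Every test section $f$ satisfies $\pi_*f\le C\varphi$ for some constant $C$.

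(b) If $(f_n)$ is negligible, then $\pi_*f_n\le\varepsilon_n\varphi$ with $\varepsilon_n\to0$.

*Proof.* We prove both statements by induction on $d$, for sections supported over objects with $\dim\operatorname{Aut}<d$. The case $d=0$ is vacuous. Every chart satisfies such a bound for some $d$.

By a partition of unity, we may work near one point $u\in U(F)$, with image $y$. Let $\tau$ be a transfer map as in Lemma 2.1. If $(f_n)$ is negligible, dominated convergence shows that $\tau f_n$ decreases to zero at every point above $\mathcal U$. In particular $(\tau f_n)$ is negligible.

*Case 1: $y\in\mathcal U(F)$.* By Lemma 4.1 we may transfer to a compact neighbourhood in $U_0(F)$ that lies over $\mathcal U$ and on which $f_0>0$. There $\tau f\le Cf_0$. By Dini's theorem, $\tau f_n\le\varepsilon_nf_0$ with $\varepsilon_n\to0$.

*Case 2: $y\notin\mathcal U(F)$.* Transfer to the polydisc $B$ of Lemma 4.3, and write $\pi$ also for that chart. The closure of $A=B\setminus tB$ is compact and misses $B_0\times\{0\}$. By induction, $\pi_*(1_Am)\le C\varphi$. Up to a null set, $t^jB$ is the disjoint union of the sets $t^iA$ with $i\ge j$. Hence
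$$\pi_*(1_{t^jB}\,m)\le\frac{Cq^j}{1-q}\,\varphi.\tag{4.1}$$
Taking $j=0$ proves (a).

For (b), choose a continuous function $0\le\theta_j\le1$ on $B$, supported in $t^jB$ and equal to $1$ near $B_0\times\{0\}$. By (4.1), $\pi_*(\theta_j\tau f_n)\le C'q^j\varphi$, with $C'$ independent of $j$ and $n$. For fixed $j$, the induction hypothesis applies to the negligible sequence $(1-\theta_j)\tau f_n$. Therefore
$$\limsup_n\ \operatorname{ess\,sup}(\pi_*f_n/\varphi)\le C'q^j$$
for every $j$. This proves (b). ∎

Applying (a) to the chart $M$ itself shows that $\varphi$ is locally bounded below by positive continuous half-densities on $M(F)$. In particular, $0<\varphi<\infty$ almost everywhere.

## 5. Proof of Theorem A

### 5.1. Boundedness

Let $H=H_\lambda(x)$, and let $U',f'$ be given by Lemma 2.3 applied to $f_0$. For a measurable function $0\le\chi\le1$ on $U'(F)$, put
$$T_\chi\psi=p_{2*}\bigl(\chi f'\,p_1^*(\psi/\varphi)\bigr).$$
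Thus $T_1=H$. By Lemma 2.3 and Proposition 4.4(a), applied to $\lambda$ and $\lambda^*$,
$$H\varphi\le C\varphi,\qquad H^\dagger\varphi\le C\varphi .$$

For $\psi,\psi'\ge0$, the Cauchy–Schwarz inequality for the measure $\chi f'\,p_2^*\varphi$ gives
$$\langle T_\chi\psi,\psi'\rangle^2\le\langle\psi^2/\varphi,\ H^\dagger\varphi\rangle\ \langle T_\chi\varphi,\ \psi'^2/\varphi\rangle .$$
This is Schur's test:
$$T_\chi\varphi\le a\varphi\quad\Longrightarrow\quad\|T_\chi\|\le\sqrt{aC}.\tag{5.1}$$

Taking $\chi=1$ shows that $H$ is bounded. Applying this to $|\psi|$ gives absolute convergence almost everywhere. The identities (2.2) now hold on $\mathcal H$, so the Hecke operators commute and are normal.

### 5.2. Compactness

**Lemma 5.1.** Let $\lambda\ne0$. There is an $N$ such that, for every $y\in\mathcal U(k)$, the morphism
$$(p_1,p_2):Z_{N\lambda}(x)\to\mathcal B\times\mathcal B$$
is smooth at the generic point of $p_2^{-1}(y)$.

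*Proof.* The tangent map is $H^1(\mathfrak a_1\cap\mathfrak a_2)\to H^1(\mathfrak a_1)\oplus H^1(\mathfrak a_2)$. So the morphism is smooth wherever $H^1(\mathfrak a_1+\mathfrak a_2)=0$, or equivalently $\operatorname{Hom}(\mathfrak a_1+\mathfrak a_2,\omega_X)=0$.

Fix $y_2=y$ and trivialize it on the formal disc at a geometric point over $x$. This embeds the finite-dimensional space $V=\operatorname{Hom}(\mathfrak a_2,\omega_X)$ in $\mathfrak g^*[[t]]\,dt$. The coordinates of its elements generate a finitely generated extension $k'\subset k((t))$ of $k$.

Since $k((t))$ has infinite transcendence degree over $k$, we can choose $h\in G(k[[t]])$ in the big cell with coordinates algebraically independent over $k'$. Let $e$ be a lowest root vector. Its orbit spans $\mathfrak g$, so the map
$$V\to k[[t]]\,dt,\qquad v\mapsto v(\operatorname{Ad}_he)$$
is injective. It remains injective modulo $t^N$ for large $N$.

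Take the modification $y_1$ given by $ht^{N\lambda}$, with arbitrary choices at the other points over $x$. The highest root pairs positively with $\lambda$, so $\mathfrak a_1$ contains $t^{-N}\operatorname{Ad}_he$. An element $v\in V$ that extends to $\mathfrak a_1+\mathfrak a_2$ therefore has $v(\operatorname{Ad}_he)\equiv0\bmod t^N$. Hence $v=0$.

The set of $y$ that admit a modification of type $N\lambda$ with $H^1(\mathfrak a_1+\mathfrak a_2)=0$ is open, because $p_2$ is smooth. These sets increase with $N$, since $\mathfrak a_1+\mathfrak a_2$ increases with $N$ for fixed $h$. They cover the quasi-compact stack $\mathcal U$, so one of them contains it. Finally, the geometric fibres of $p_2$ are irreducible. ∎

A normal operator with a compact power is compact. Since $H_\lambda(x)^N=H_{N\lambda}(x)$, we may replace $\lambda$ by $N\lambda$.

Let $O\subset U'$ be the preimage of the open set in $Z$ where $(p_1,p_2)$ is smooth and $p_1$ lands in $M$. By Lemma 5.1 and the density of $M$, the set $O$ is dense in every fibre of $p_2:U'\to\mathcal B$ over $\mathcal U$.

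Choose continuous functions $\chi_n\geq 0$, compactly supported in $O(F)$ and increasing to $1$ there. The sequence $(1-\chi_n)f'$ is negligible. By Proposition 4.4(b) and (5.1),
$$\|H-T_{\chi_n}\|=\|T_{1-\chi_n}\|\to0 .$$

We show that each $T_{\chi_n}$ is Hilbert–Schmidt. On the compact set $p_1(\operatorname{supp}\chi_n)\subset M(F)$ we have $\varphi\ge e$, for some positive continuous half-density $e$. The map $O\to\mathcal B\times\mathcal B$ is smooth. So $T_{\chi_n}$ has an integral kernel, bounded by
$$(p_1,p_2)_*\bigl(\chi_nf'/p_1^*e\bigr).$$

This is the pushforward of a test section for the stack $\mathcal B\times\mathcal B$. By Lemma 2.1 and a partition of unity, we may transfer it to finitely many product charts. On each of them it is bounded by a product of two test sections. By Proposition 4.4(a), the kernel is at most $C_n\,\varphi\boxtimes\varphi$, which is square integrable.

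Thus $H$ is a norm limit of Hilbert–Schmidt operators, and is compact.

### 5.3. Non-adjoint groups

For general $G$, the operators are defined by the same formula on coarse spaces. After shrinking the moduli spaces, $M_G\to M_{G_{\rm ad}}$ is étale with fibres of bounded cardinality. The Hecke correspondence for $G$, with the isomorphism (2.1), is the base change of the one for $G_{\rm ad}$ along either projection.

Partition $M_G(F)$ into finitely many Borel sets that inject into $M_{G_{\rm ad}}(F)$. Then $H_\lambda^G(x)$ becomes a finite matrix of positivity-preserving operators, each dominated by $H^{G_{\rm ad}}_\lambda(x)$. By the Dodds–Fremlin theorem [DF], a positivity-preserving operator on $L^2$ that is dominated by a compact one is compact. Together with (2.2), this proves Theorem A for $G$.

A chart for $G$ is also a chart for $G_{\rm ad}$. The pushforward of a test section to $M_G$ is bounded by the pullback of its pushforward to $M_{G_{\rm ad}}$. So Theorem C holds for $G$ as well. ∎

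## 6. Proof of Theorem B

Let $G=PGL_n$. The correspondence $Z_{\omega_1}(x)$ is given locally by inclusions of vector bundles $E_1\subset E_2$, of colength one at each geometric point over $x$. The opposite convention gives the adjoint operator, which has the same kernel.

We use a theorem of Harish-Chandra: if all regular semisimple orbital integrals of $\Phi\in C_c^\infty(\mathfrak{gl}_m(F))$ vanish, then so do all its semisimple orbital integrals. For archimedean $F$ this follows from his limit formula [HC2], applied to centralizers. For non-archimedean $F$ it follows from his density theorem [HC3, Theorem 3.1].

Suppose $\psi\in\mathcal H$ is killed by all $H_{\omega_1}(x)$. By normality it is also killed by their adjoints. By Theorem C and Cauchy–Schwarz, its pullback to any chart is locally integrable. Fix $y_0\in M(F)$. We show that $\psi$ vanishes near $y_0$.

**A family of modifications.** By Tsen's theorem there is a finite extension $F_1/F$ over which $y_0$ comes from a vector bundle. Enlarge it so that $X(F_1)\ne\emptyset$. The manifold $X(F_1)$ is not covered by $S$ and the points defined over proper intermediate fields. So there is a closed point $x\notin S$ with residue field $F_1$, and the bundle $y_0$ is trivial at $x$.

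Choose a rational function $z$ on $X$ that is étale at $x$ and whose value generates $F_1$. Put $m=n\deg x$. Let $\Sigma\subset\operatorname{Sym}^mX$ be an open neighbourhood of $nx$, consisting of divisors disjoint from $S$ along which $z$ is étale and injective on geometric points. Let $M_0$ be the component of $M$ containing $y_0$.

Let $\mathcal Q$ classify modifications $(y_1,y_2)$, with $y_1\in M_0$, given locally by inclusions $E_1\subset E_2$ whose determinant has divisor in $\Sigma$. The geometric fibres of $p_1$ and $p_2$ are open in Quot schemes of torsion quotients, and both maps are smooth.

The map $\mathcal Q\to M_0\times\Sigma$ is projective and flat. Its geometric fibres are irreducible, being images of iterated projective bundles. They are generically reduced, since the map is smooth where $E_2/E_1$ is cyclic.

Over reduced divisors, the residue pairing formed with $dz$ gives, as in (2.1), an isomorphism
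$$\omega_{\mathcal Q/\Sigma}^2\simeq p_1^*K\otimes p_2^*K .$$
By the preceding paragraph, its divisor of zeros and poles on $\mathcal Q$ is pulled back from a divisor supported on the discriminant in $\Sigma$. Shrink $\Sigma$ and divide by an equation of that divisor. We get an isomorphism on all of $\mathcal Q$ that is a scalar multiple of the original one over each reduced divisor.

Let $f$ be a smooth half-density with compact support near $y_0$. Let $b$ be a smooth density with small compact support in $\Sigma(F)$, positive at $nx$. Then
$$\nu=p_1^*f\cdot\overline{p_2^*\psi}\cdot b$$
is a finite complex measure on $\mathcal Q(F)$. At a reduced divisor $D$, the density of its pushforward to $\Sigma(F)$ is a multiple of
$$\Bigl\langle\prod_{x'\in D}H_{\omega_1}(x')f,\ \psi\Bigr\rangle=0.$$
So this pushforward vanishes.

**Passage to matrices.** By Hensel's lemma, on an étale neighbourhood of $(y_0,nx)$ the bundle $y_1$ can be trivialized along the universal divisor. This makes $E_2/E_1$ a well-defined family of sheaves of length $m$. We take the supports of $f$ and $b$ small enough to lift to that neighbourhood.

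In a local basis of $H^0(E_2/E_1)$, multiplication by $z$ is a matrix $A(u)\in\mathfrak{gl}_m$, for $u\in\mathcal Q$. The map
$$(u,h)\mapsto\bigl(p_2(u),\ hA(u)h^{-1}\bigr)\in\mathcal B\times\mathfrak{gl}_m,\qquad h\in GL_m,\tag{6.1}$$
is smooth. Indeed, for fixed $E_2$ the Quot scheme is smooth over the stack of torsion sheaves, because $\operatorname{Ext}^1(E_2,E_2/E_1)=0$. Over $\Sigma$, the function $z$ maps that stack étale to $[\mathfrak{gl}_m/GL_m]$.

Use a smooth partition of unity subordinate to the choices of basis, and a smooth compactly supported probability measure in $h$. Pushing $\nu$ forward by $hA(u)h^{-1}$ gives a compactly supported measure $\Phi(A)\,dA$ on $\mathfrak{gl}_m(F)$.

The function $\Phi$ is smooth. To see this, transfer the smooth factors along (6.1) to product charts $V\times\mathfrak{gl}_m$. Then integrate over $V(F)$ against the locally integrable pullback of $\overline\psi$.

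The characteristic polynomial of $A(u)$ depends only on the image of $u$ in $\Sigma$. So $\Phi\,dA$ pushes forward to zero under the characteristic polynomial map. Each regular semisimple fibre of that map is a single $GL_m(F)$-orbit. Hence all regular semisimple orbital integrals of $\Phi$ vanish.

By Harish-Chandra's theorem, the orbital integral of $\Phi$ also vanishes at the semisimple matrix $A_0$ of multiplication by $z(x)$ on $F_1^n$. On our support, $A(u)$ is conjugate to $A_0$ exactly when $E_2=E_1(x)$. This locus is identified by $p_1$ with an open subset of $M$, and $p_1=p_2$ on it.

Since (6.1) is smooth, Fubini's theorem expresses the orbital integral as an integral over this locus. We get
$$\int_{M(F)}a\,f\,\overline\psi=0,$$
where $a$ is a positive continuous function near $y_0$ that does not depend on $f$. As $f$ was arbitrary, $\psi$ vanishes near $y_0$. Hence $\psi=0$.

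The decomposition into finite-dimensional eigenspaces now follows from Theorem A and the spectral theorem. ∎

**Remark.** Let $F\ne\mathbb C$, $G=PGL_2$, $S=\emptyset$ and $g\ge2$. Consider the constant bundle of conics without $F$-points. Since $X(F)$ is compact, all nearby bundles in a chart also have fibres without $F$-points over $X(F)$. This gives a nonempty open subset of $M(F)$. Over it, $Z_\lambda(x)$ has no $F$-points for any $\lambda\ne0$ and $x\in X(F)$, because its fibres map to these conics. Half-densities supported there are killed by all Hecke operators at rational points. So for $F\neq\mathbb C$, part (3) of the conjecture requires closed points, as in Theorem B.
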